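\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{con}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sQ}{\mathcal{Q}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\coker}{coker}

\begin{document}
\title[Mumford's conjecture in positive characteristic]{Separably rationally connected varieties --\\ the failure of Mumford's conjecture in positive characteristic}
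\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Over every algebraically closed field of positive characteristic we construct a smooth projective variety which has no nonzero covariant tensor of positive degree and is not separably rationally connected.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective variety over an algebraically closed field $k$. A rational curve $g\colon\PP^1\to X$ is \emph{free} if $g^*T_X$ is nef, and \emph{very free} if $g^*T_X$ is ample. The variety $X$ is \emph{separably rationally connected} if it carries a very free rational curve; in characteristic zero this is the same as being rationally connected. Such a variety has no covariant tensors \cite[IV.3.8]{Kol96}, and Mumford's conjecture predicts that tensors are the only obstruction. The conjecture is usually stated over the complex numbers. In arbitrary characteristic it reads as follows.

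\begin{con}\label{mum}
Let $X$ be a smooth projective variety over $k$. If
$$H^0\big(X,(\Omega^1_X)^{\otimes m}\big)=0\quad\text{for all }m\geq1,$$
then $X$ is separably rationally connected.
\end{con}

For surfaces this is a consequence of Castelnuovo's criterion, which holds in every characteristic \cite{Zar58}. Over the complex numbers, threefolds were settled in \cite{KMM92}. Lazi\'c and Peternell \cite{LP17} obtained partial results in higher dimensions, in particular for fourfolds. As explained there, the complex conjecture follows from the nonvanishing conjecture for the canonical bundle. A proof of nonvanishing has recently appeared in \cite{Ope26}, see also \cite{CP26}.

This leaves positive characteristic. Here rational curves need not deform freely, and differential forms have been the main tool for showing that they do not. Koll\'ar \cite{Kol95} found such forms on inseparable covers with ample anticanonical bundle, and Waldron and Witaszek \cite{WW26} constructed a smooth Fano fourfold in characteristic two without free rational curves. In the other direction, \cite{She10,Tia15} relate the failure of separable rational connectedness to foliations and to instability of the tangent bundle. Jovinelly, Lehmann and Riedl \cite{JLR26} single out the varieties without pluridifferential forms, on which many rational curves are expected, in their proof that globally $F$-regular varieties are rationally chain connected.

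We show that Conjecture \ref{mum} is false in every positive characteristic. In characteristic $p$, symmetric powers and Frobenius pullbacks need not embed in tensor powers, so one could try to save the conjecture by strengthening its hypothesis. We therefore consider the bundles $\Gamma(\Omega^1_X)$ attached to all polynomial representations $\Gamma$ of the general linear group, see Definition \ref{dfn:poly}. These include $(\Omega^1_X)^{\otimes m}$, the bundles $S^m\Omega^q_X$ appearing in the variant of the conjecture in \cite{BC16}, and all their Frobenius pullbacks.

From now on $k$ is an arbitrary algebraically closed field of characteristic $p>0$, for instance $\overline{\mathbb F}_p$. We fix a multiple $d$ of $p$ with $d\geq4$.

\begin{thm}\label{main}
For every $n\geq 6d^2-2$ there exist a smooth projective variety $X$ of dimension $n$ over $k$ and a surjective morphism $f\colon X\to Z$ to a smooth rational fourfold such that:
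\begin{enumerate}
\item[(i)] $H^0\big(X,\Gamma(\Omega^1_X)\big)=0$ for every polynomial representation $\Gamma$ of positive degree;
\item[(ii)] every free rational curve on $X$ is contracted by $f$.
\end{enumerate}
In particular, $X$ is a counterexample to Conjecture \ref{mum}.
\end{thm}

By (ii), two general points of $X$ cannot even be joined by a chain of free rational curves. We have made no attempt to minimize the dimension.

We deduce Theorem \ref{main} from a general construction. It says that in positive characteristic any line bundle on any smooth projective variety can be turned into a sheaf of differential forms, and that this can be done without creating other tensors.

\begin{thm}\label{thm:realize}
Let $Z$ be a smooth projective variety of positive dimension over $k$, and let $L$ be any line bundle on $Z$. Then there exist a smooth projective variety $X$ of dimension $n=d(\dim Z+2)-2$ and a separable surjective morphism $f\colon X\to Z$ with $f_*\OO_X=\OO_Z$, such that the following holds.
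\begin{enumerate}
\item[(i)] There is a nonzero map $f^*L\to\Omega^{n-1}_X$.
\item[(ii)] Let $M$ be a line bundle on $Z$, and assume that
$$H^0\big(X,\Gamma(\Omega^1_X)\otimes f^*M\big)\neq0$$
for a polynomial representation $\Gamma$ of positive degree. Then there are integers $b\geq0$, $c\geq1$ and a polynomial representation $\Gamma'$ such that $b+\deg\Gamma'>0$ and
$$H^0\big(Z,\Gamma'(\Omega^1_Z)\otimes L^{b}\otimes M^{c}\big)\neq0.$$
\end{enumerate}
\end{thm}

The general fibres of $f$ are inseparable covers of Fano complete intersections, as in \cite{Kol95} and \cite[V.5]{Kol96}. We use the borderline case, exploited also by Totaro \cite{Tot16}, in which Koll\'ar's line bundle of forms is trivial. In Section \ref{sec:fibres} we control all tensors on these covers by a stability argument. The main new point, in Section \ref{sec:families}, is that in a family of such covers the forms can be made to span any line bundle on the base. Thus there is no semipositivity at all; compare Moret-Bailly's abelian surfaces over $\PP^1$ \cite{MB81}, whose Hodge bundle has a negative summand but positive determinant. The reason is that the forms depend only on the differentials of the equations. We choose equations which are very singular at one point of each fibre, and we move the fibres away from that point by adding $p$-th powers.

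In Section \ref{sec:irrational} we apply Theorem \ref{thm:realize} twice, to two line bundles $L_1$ and $L_2$ on a rational fourfold. They are chosen so that the cone which they span meets the pseudoeffective cone in a single irrational ray. The existence of this ray rules out very free curves, and its irrationality rules out tensors.

Our examples are rationally chain connected, and they have tensors of arbitrarily large degree with values in a fixed ample line bundle, see Remarks \ref{rem:rcc} and \ref{rem:twisted}. Hence they do not decide whether the absence of tensors implies rational chain connectedness, nor whether the twisted criterion of \cite{CDP15} extends to positive characteristic.

\section{Preliminaries}\label{prelim}

We write $F$ for the absolute Frobenius morphism. An open subset is \emph{big} if its complement has codimension at least $2$. Stability always means slope stability. If $s$ is a section of the $p$-th power of a line bundle $H$ on a smooth variety $W$, then differentiating in local trivializations of $H$ gives a well defined section $\dd s$ of $\Omega^1_W\otimes H^p$.

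\begin{dfn}\label{dfn:poly}
A \emph{polynomial representation of degree $m\geq0$} is a finite dimensional representation $\Gamma$ of $\GL_n$ whose matrix coefficients are homogeneous polynomials of degree $m$. If $\sE$ is a vector bundle of rank $n$, then $\Gamma(\sE)$ denotes the associated vector bundle.
\end{dfn}

The weights of such a representation are vectors of nonnegative integers with sum $m$. Its composition factors are again polynomial of degree $m$, and they are defined over $\Fp$ by \cite[II.2.9]{Jan03}. Representations of degree $0$ are trivial.

\begin{lem}\label{lem:free}
Let $X$ be a smooth projective variety, let $M$ be a line bundle on $X$, and assume that $H^0\big(X,\Gamma(\Omega^1_X)\otimes M\big)\neq0$ for a polynomial representation $\Gamma$. Then $\deg g^*M\geq0$ for every free rational curve $g\colon\PP^1\to X$. The inequality is strict if $g$ is very free and $\deg\Gamma>0$.
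\end{lem}

\begin{proof}
The deformations of $g$ sweep out a dense subset of $X$ \cite[II.3]{Kol96}, so we may assume that the given section does not vanish identically along $g$. If $g^*T_X=\bigoplus\OO(a_i)$, then $g^*\Gamma(\Omega^1_X)$ is a sum of line bundles of degrees $-\sum\mu_ia_i$, where $\mu$ runs over the weights of $\Gamma$. Both claims follow.
\end{proof}

The next lemma converts a tensor into subsheaves. The method goes back to Bogomolov \cite{Bog79}, and in positive characteristic to Ramanan and Ramanathan \cite{RR84}. We give the proof in the form we need.

\begin{lem}\label{lem:kempf}
Let $\sE$ be a vector bundle of rank $n$ and let $M$ be a line bundle on a smooth variety $X$, not necessarily proper. Assume that $H^0\big(X,\Gamma(\sE)\otimes M\big)\neq0$ for a polynomial representation $\Gamma$ of positive degree. Then there are integers $\ell\geq0$, $c\geq1$ and a nonempty finite family of nonzero saturated subsheaves $\sS_i\subseteq F^{\ell*}\sE$, possibly with repetitions, such that
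$$H^0\Big(X,M^c\otimes\bigotimes\nolimits_i\det\sS_i\Big)\neq0.$$
\end{lem}

\begin{proof}
Passing to a composition factor, we may assume that $\Gamma$ is defined over $\Fp$. Let $K=k(X)$. After trivializing $\sE$ and $M$ at the generic point, the section becomes a nonzero vector $v\in\Gamma\otimes K$. For a nontrivial one-parameter subgroup $\lambda$ of $\GL_n$ over $\overline K$, let $\|\lambda\|$ be the Euclidean norm of its vector of weights, and let $\nu(\lambda)$ be the least $\lambda$-weight occurring in $v$. The scalar subgroup has $\nu>0$. By Kempf's theorem \cite[Theorem 4.2]{Kem78}, the function $\nu(\lambda)/\|\lambda\|$ attains its maximum at some $\lambda$ defined over the perfect closure of $K$.

Replacing $\sE$, $M$ and the section by their pullbacks under some $F^\ell$, and changing the trivialization, we may assume that $\lambda(t)=\operatorname{diag}(t^{a_1},\dots,t^{a_n})$. All $a_j$ are nonnegative, since replacing a negative $a_j$ by $0$ would decrease $\|\lambda\|$ without decreasing $\nu(\lambda)$. Set $\nu=\nu(\lambda)>0$, and let $\bar v$ be the component of $v$ in the weight space $\Gamma_\nu$.

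The centralizer of $\lambda$ is $G=\prod_i\GL_{n_i}$, where $n_i$ is the multiplicity of the weight $i$. Let $\chi=\prod_i\det_i^{\,i}$, and let $G'$ be the reduced identity component of $\ker\chi$. We claim that $\bar v$ is $G'$-semistable. Otherwise, the Hilbert--Mumford criterion gives a one-parameter subgroup $\mu$ of $G'$ such that all $\mu$-weights of $\bar v$ are positive. It commutes with $\lambda$ and is orthogonal to $\lambda$. For $j\gg0$ we then have
$$\nu(j\lambda+\mu)\geq j\nu+1\quad\text{and}\quad\|j\lambda+\mu\|=j\|\lambda\|+O(1/j),$$
contradicting the choice of $\lambda$. Hence there is a $G'$-invariant homogeneous polynomial $\psi$ on $\Gamma_\nu$, of degree $c\geq1$ and with coefficients in $k$, such that $\psi(\bar v)\neq0$. We have $G=G'\cdot\lambda(\mathbb G_m)$ and $\nu>0$. So, after replacing $\psi$ by a power, we may assume that $\psi(gu)=\chi(g)^{h}\psi(u)$ for all $g\in G$ and some $h\geq1$.

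Let $\sE^i\subseteq\sE$ be the saturated subsheaf whose generic fibre is the sum of the weight spaces of weight at least $i$. On a big open subset the $\sE^i$ are subbundles. There our section lies in the step of weight $\geq\nu$ of the induced filtration of $\Gamma(\sE)\otimes M$, and so it projects to a section of $\Gamma_\nu(\operatorname{gr}\sE)\otimes M$. Applying $\psi$ gives a nonzero section of
$$M^c\otimes\bigotimes_{i\geq0}\det(\sE^i/\sE^{i+1})^{ih}=M^c\otimes\bigotimes_{1\leq i\leq\max a_j}(\det\sE^i)^{h},$$
which extends to $X$.
\end{proof}

We also need the following form of a theorem of Mehta and Ramanathan.

\begin{lem}\label{lem:MR}
Let $V$ be a polarized smooth projective variety with $\mu_{\max}(\Omega^1_V)<0$, and let $\sF$ be a torsion free semistable sheaf of degree $0$. Then $F^{\ell*}\sF$ is semistable for all $\ell\geq0$, and each of its saturated subsheaves of degree $0$ is the pullback of a saturated subsheaf of $\sF$.
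\end{lem}

\begin{proof}
The first statement is \cite[Theorem 2.1]{MR83}. For the second one, by induction we may assume that $\ell=1$. Let $\sS\subseteq F^*\sF$ be a nonzero proper saturated subsheaf of degree $0$, with quotient $\sT$. Then $\sS$ and $\sT$ are semistable of degree $0$, and so are all their Frobenius pullbacks. Hence $\mathcal{H}om(\sS,\sT)$ is semistable of degree $0$ by \cite[Theorem 3.23]{RR84}. Since all nonzero torsion free quotients of $T_V$ have positive degree, the map $T_V\to\mathcal{H}om(\sS,\sT)$ induced by the canonical connection on $F^*\sF$ vanishes. We conclude by Cartier descent.
\end{proof}

We end the section with a standard dimension count.

\begin{lem}\label{lem:count}
Let $U$ be a finite dimensional space of sections of a vector bundle on a variety $T$. Assume that at every point of $T$ the values of the elements of $U$ span a space of dimension at least $\kappa$. Then the locus where $j$ general elements of $U$ are linearly dependent has dimension at most $\dim T-\kappa+j-1$.
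\end{lem}

\begin{proof}
The set of all $(x,[\lambda],u)\in T\times\PP^{j-1}\times U^j$ with $\sum\lambda_iu_i(x)=0$ has codimension at least $\kappa$. Now project to $U^j$.
\end{proof}

\section{Fano complete intersections}\label{sec:fibres}

In this section we study the sheaves which will govern the tensors on the fibres of $f$. Degrees are taken with respect to $\OO(1)$.

\begin{lem}\label{lem:stable}
Let $V\subseteq\PP^N$ be a smooth complete intersection with $\dim V\geq3$ and $K_V=\OO_V(-d)$, and let $\omega\in H^0\big(V,\Omega^1_V(d)\big)$ have finitely many zeros. Then $\mu_{\max}(\Omega^1_V)<0$, and the sheaf
$$\sE=\coker\big(\omega\colon\OO_V(-d)\to\Omega^1_V\big)$$
is torsion free and stable of degree $0$.
\end{lem}

\begin{proof}
By the Grothendieck--Lefschetz theorem, $\Pic V$ is generated by $\OO_V(1)$. By \cite[\S1]{Del73}, in every characteristic we have
\begin{equation}\label{eq:bott}
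H^j\big(V,\Omega^i_V(-t)\big)=0
\end{equation}
if $i+j<\dim V$ and either $t>0$, or $t=0$ and $i\neq j$. A subsheaf of $\Omega^1_V$ of rank $i$ and of nonnegative degree gives a nonzero section of $\Omega^i_V$. This is impossible for $0<i<\dim V$ by \eqref{eq:bott}, and for $i=\dim V$ since $V$ is Fano. Thus $\mu_{\max}(\Omega^1_V)<0$.

The sheaf $\sE$ has degree $0$, and it is torsion free because $\omega$ does not vanish along a divisor. Let $V^\circ$ be the complement of the zeros of $\omega$. To prove stability, it is enough to show that $H^0\big(V^\circ,\bigwedge^i\sE\big)=0$ for $1\leq i\leq\dim V-2$. On $V^\circ$ we have the exact Koszul complex
$$0\to\OO_V(-id)\to\Omega^1_V(-(i-1)d)\to\dots\to\Omega^i_V\to\textstyle\bigwedge^i\sE\to0,$$
so it suffices that $H^j\big(V^\circ,\Omega_V^{i-j}(-jd)\big)=0$ for $0\leq j\leq i$. Removing finitely many points does not change the cohomology of a vector bundle in degrees at most $\dim V-2$, and we conclude by \eqref{eq:bott}.
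\end{proof}

\begin{pro}\label{pro:subsheaves}
In the situation of Lemma \ref{lem:stable}, let
$$0\to\sF_0\to\sF\to\sE\to0$$
be an exact sequence such that $\sF_0$ is a trivial vector bundle and $\Hom(\sF,\OO_V)=0$. Let $\sS\subseteq F^{\ell*}\sF$ be a saturated subsheaf. Then $\deg\sS\leq0$, and if equality holds, then either $\sS=F^{\ell*}\sF$ or $\sS\subseteq F^{\ell*}\sF_0$.
\end{pro}

\begin{proof}
The sheaf $\sF$ is torsion free and semistable of degree $0$. By Lemma \ref{lem:MR} we may assume that $\ell=0$ and $\deg\sS=0$. Suppose that $\sS\not\subseteq\sF_0$. The image of $\sS$ in $\sE$ is nonzero and has nonnegative degree, hence it has full rank by Lemma \ref{lem:stable}. Therefore the torsion free sheaf $\sT=\sF/\sS$ is generically generated by the image of $\sF_0$, and there is an injection $\OO_V^{\oplus\rk\sT}\to\sT$. As $\deg\sT=0$, it is an isomorphism on a big open subset, so $\sT^{**}$ is trivial. Now $\Hom(\sF,\OO_V)=0$ forces $\sT=0$.
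\end{proof}

We next check that this situation occurs for equations of a special shape. Fix an integer $r\geq3$, and set
$$N=rd-1\quad\text{and}\quad e=d/p.$$
Let $\Sigma\subseteq H^0\big(\PP^N,\OO(d)\big)$ be the subspace spanned by
$$x_0x_1^{d-1},\qquad x_0x_2^{d-1},\qquad\text{and all monomials of degree $d$ in }x_1,\dots,x_N.$$
We divide $\PP^N$ into the point $o=(1:0:\dots:0)$ and the two sets
$$T_1=\{(x_1,x_2)\neq(0,0)\},\qquad T_2=\{x_1=x_2=0\}\setminus\{o\}.$$
On the charts $x_1=1$ and $x_2=1$, the space $\Sigma$ contains all affine coordinate functions. On a chart $x_j=1$ with $j\geq3$, it contains all of them except $x_0$. Hence the values of the differentials $\dd s$ with $s\in\Sigma$ span a space of dimension
\begin{equation}\label{eq:ranks}
N\ \text{ at each point of }T_1,\qquad\text{at least }N-1\ \text{ at each point of }T_2.
\end{equation}

\begin{dfn}\label{dfn:datum}
A \emph{datum} consists of elements $s_i,s'_{il}\in\Sigma$, a matrix $a=(a_{ji})$ with entries in $k$, and forms $g_j$ of degree $e$ on $\PP^N$, where $1\leq i\leq r$, $1\leq j\leq r-1$ and $1\leq l\leq r-2$. It defines the subscheme
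$$V=\Big\{\sum\nolimits_ia_{ji}^ps_i+g_j^p=0\ \text{ for }1\leq j\leq r-1\Big\}\subseteq\PP^N$$
and the sheaf
$$\sF=\coker\big(\OO_V(-d)^{\oplus r}\to\Omega^1_{\PP^N}|_V\oplus\OO_V^{\oplus(r-2)}\big),$$
where the map on the $i$-th summand is $(\dd s_i,s'_{i1},\dots,s'_{i,r-2})$. The datum is \emph{good} if:
\begin{enumerate}
\item[(a)] $a$ has rank $r-1$, and $V$ is smooth of codimension $r-1$;
\item[(b)] $\dd s_1,\dots,\dd s_r$ are linearly independent at all but finitely many points of $V$;
\item[(c)] $\Hom(\sF,\OO_V)=0$.
\end{enumerate}
\end{dfn}

Assume that (a) and (b) hold. After a linear change of the $s_i$ we may assume that $a=(\mathrm{Id}\,|\,0)$. Then $V$ is given by the equations $s_j+g_j^p=0$ for $j<r$, its conormal bundle is spanned by $\dd s_1,\dots,\dd s_{r-1}$, and $K_V=\OO_V(-d)$. Thus Lemma \ref{lem:stable} applies to $\omega=\dd s_r|_V$, and there is an exact sequence
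\begin{equation}\label{eq:ext}
0\to\sF_0=\OO_V^{\oplus(r-2)}\to\sF\to\sE\to0.
\end{equation}
In particular, Proposition \ref{pro:subsheaves} applies to every good datum.

\begin{lem}\label{lem:good}
Good data form a nonempty open subset of the vector space of all data.
\end{lem}

\begin{proof}
Conditions (a) and (b) are open. Where they hold, so is (c): the space $\Hom(\sF,\OO_V)$ is the kernel of the linear map
$$\Phi\colon H^0\big(V,T_{\PP^N}|_V\big)\oplus k^{r-2}\to H^0\big(V,\OO_V(d)\big)^{\oplus r},\quad(\xi,c)\mapsto\Big(\dd s_i(\xi)+\sum\nolimits_lc_ls'_{il}\Big)_i,$$
whose source and target have constant dimension.

To find a good datum, take $a=(\mathrm{Id}\,|\,0)$ and general $s_i$. By \eqref{eq:ranks} and Lemma \ref{lem:count}, the locus $D_j\subseteq\PP^N$ where $\dd s_1,\dots,\dd s_j$ are linearly dependent has dimension at most $j-1$. For general $g_j$, the hypersurface $s_j+g_j^p=0$ misses any given finite set. Choosing the $g_j$ one at a time, we arrange that $V\cap D_{r-1}$ is empty and $V\cap D_r$ is finite. This gives (a) and (b).

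The kernel of $\Phi$ on the first summand is $\Hom(\sE,\OO_V)$, which vanishes since $\sE$ is stable of degree $0$ and of rank at least $2$. By the Euler sequence this summand has dimension $(N+1)^2-1$. The vectors $(s'_{il})_i$ can be chosen freely in $\Sigma^{\oplus r}$, and the image of $\Sigma^{\oplus r}$ in the target of $\Phi$ has dimension at least $r(\dim\Sigma-r+1)$. Since $N\geq11$ and $r\leq N$, we have $\dim\Sigma\geq\binom{N+3}{4}\geq6(N+1)^2$, and so
$$r(\dim\Sigma-r+1)\geq(N+1)^2-1+(r-2).$$
Therefore $\Phi$ is injective for general $s'_{il}$.
\end{proof}

\section{Families of inseparable covers}\label{sec:families}

In this section we prove Theorem \ref{thm:realize}. The only singularities which we meet are those considered by Koll\'ar \cite{Kol95}, and we recall his local computation.

\begin{lem}\label{lem:resolve}
Let $q$ be a quadratic form in $y_1,\dots,y_n$ whose associated bilinear form is nondegenerate, with $n\geq3$. Then the singularity $w^p=q(y)$ is resolved by a sequence of blowups of closed points, and the $(n-1)$-form
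$$\eta=(-1)^l\,\frac{\dd y_1\wedge\dots\wedge\widehat{\dd y_l}\wedge\dots\wedge\dd y_n}{\partial q/\partial y_l},$$
which does not depend on $l$, is regular on the resolution.
\end{lem}

\begin{proof}
The form is independent of $l$ because $\dd q=0$ on the hypersurface. Hence it is regular outside the origin. If $p=2$, then the exceptional divisor of the blowup of the origin is the smooth quadric $w^2=q(y)$ in $\PP^n$, so the blowup is smooth. If $j\geq3$ is odd and $p\neq2$, then the exceptional divisor of the blowup of $w^j=q(y)$ is the cone $q(y)=0$ in $\PP^n$. The blowup is smooth away from the vertex, where it has the equation $w^{j-2}=q(y/w)$. So $\lfloor p/2\rfloor$ blowups give a resolution.

At the generic point of the $i$-th exceptional divisor, $w$ is a uniformizer and $y=w^iy'$, where $y'$ is a nonvanishing vector of regular functions. The numerator of $\eta$ is then divisible by $w^{i(n-1)-1}$, and for a suitable $l$ the denominator is $w^i$ times a unit. As $i(n-2)-1\geq0$, the form has no pole.
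\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:realize}]
Set $r=\dim Z+2$. We use the notation $N=rd-1$, $e=d/p$ and $\Sigma$ from Section \ref{sec:fibres}. Note that $n=N-1$, and that $n$ is even if $p=2$.

\medskip

\emph{Step 1. The ambient projective bundle.} Let $A_0$ be the square of a very ample line bundle on $Z$. Since $d>3$, there is a very ample line bundle $B$ such that
$$B_3=L\otimes K_Z^{-1}\otimes B^{d-3}\otimes A_0^{2-N}$$
is very ample. Set
$$B_0=A_0\otimes B^{1-d},\qquad B_1=B_2=B,\qquad B_4=\dots=B_N=A_0,$$
so that $\bigotimes_jB_j=L\otimes K_Z^{-1}$. Let $\rho\colon W\to Z$ be the projective bundle of rank one quotients of $\bigoplus_jB_j$. Let $H$ be its tautological line bundle, and let $x_j\in H^0\big(W,H\otimes\rho^*B_j^{-1}\big)$ be the homogeneous coordinates. Then $\dim W=n+r-1$, and
\begin{equation}\label{eq:adjoint}
K_W\otimes H^{rd}=\rho^*L.
\end{equation}

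For a monomial $x^\mu$ write $B^\mu=\bigotimes_jB_j^{\mu_j}$, and define
$$U=\bigoplus_{x^\mu\in\Sigma}H^0(Z,B^\mu)\cdot x^\mu\subseteq H^0(W,H^d).$$
Each $B^\mu$ occurring here is a product of at least two very ample line bundles, so its sections generate $2$-jets at every point. In other words:
\begin{enumerate}
\item[$(*)$] after trivializing the $B_j$ near a point $z\in Z$, an element of $U$ becomes a regular map from a neighbourhood of $z$ to $\Sigma$, and the $2$-jet of this map at $z$ can be prescribed arbitrarily.
\end{enumerate}

\medskip

\emph{Step 2. Degeneracy loci.} Let $s_1,\dots,s_r\in U$ be general. Let $D\subseteq W$ be the locus where the $\dd s_i$ are linearly dependent, and let $D_{\mathrm{rel}}\supseteq D$ be the locus where their images in $\Omega^1_{W/Z}\otimes H^d$ are linearly dependent.

The sets $T_1$, $T_2$ and $\{o\}$ in the fibres of $\rho$ define subsets $W_1$, $W_2$ and $W_3$ of $W$, of dimensions $\dim W$, $\dim W-2$ and $r-2$. By \eqref{eq:ranks} and $(*)$, the differentials of the elements of $U$ span a space of dimension $\dim W$ at each point of $W_1$, and of dimension at least $\dim W-1$ at each point of $W_2$. Lemma \ref{lem:count} gives
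\begin{equation}\label{eq:dimD}
\dim(D\setminus W_1)\leq r-2.
\end{equation}
The same lemma, applied to the relative differentials, gives
\begin{equation}\label{eq:dimDrel}
\dim D_{\mathrm{rel}}\leq\dim Z+r-1=2r-3\leq n-2.
\end{equation}

Call $x\in D$ a \emph{fold} if the $\dd s_i(x)$ satisfy exactly one linear relation $\sum\lambda_i\,\dd s_i(x)=0$ up to scalars, and the Hessian bilinear form of $\sum\lambda_is_i$ at $x$ is nondegenerate on the $n$-dimensional space $\bigcap_i\ker\dd s_i(x)$. We claim that the closure $D'$ of the set of points of $D$ which are not folds satisfies
\begin{equation}\label{eq:nonfold}
\dim D'\leq r-2.
\end{equation}
By \eqref{eq:dimD} it suffices to work on $W_1$. The incidence variety
$$I=\Big\{(x,[\lambda],s)\in W_1\times\PP^{r-1}\times U^r\ \Big|\ \sum\lambda_i\,\dd s_i(x)=0\Big\}$$
is a vector bundle over $W_1\times\PP^{r-1}$, so it is irreducible, of dimension $r-1+\dim U^r$. Being a fold is an open condition on $I$, hence \eqref{eq:nonfold} follows once we find a single fold. Take the point $(0:1:0:\dots:0)$ over some $z\in Z$, work in the chart $x_1=1$, and let $t_1,\dots,t_{r-2}$ be local coordinates at $z$. By $(*)$ there are elements of $U$ with $2$-jets
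$$x_0,\ t_1,\ \dots,\ t_{r-2},\ q(x_2,\dots,x_N),$$
where $q$ is any quadratic form. The bilinear form of $q$ can be taken nondegenerate, since $n$ is even if $p=2$. This proves the claim.

\medskip

\emph{Step 3. The variety $X$ and the proof of} (i). Let
$$P=\{w_1^p=s_1,\ \dots,\ w_r^p=s_r\}$$
in the total space of $(H^e)^{\oplus r}$, where the $w_i$ are the tautological sections. The projection $\pi\colon P\to W$ is finite and a homeomorphism, and $P$ is smooth outside $\pi^{-1}(D)$. Set $\sN_W=\coker\big((H^{-d})^{\oplus r}\to\Omega^1_W\big)$, where the map is given by the $\dd s_i$. Since $\dd(w_i^p-s_i)=-\dd s_i$, there is an exact sequence
\begin{equation}\label{eq:OmegaP}
0\to\pi^*\sN_W\to\Omega^1_P\to\pi^*(H^{-e})^{\oplus r}\to0.
\end{equation}
Outside $D$, the sheaf $\sN_W$ is locally free of rank $n-1$, and $\det\sN_W=\rho^*L$ by \eqref{eq:adjoint}.

We describe $P$ over a fold $x$. Trivialize $H$ near $x$. An affine linear change of the $s_i$ with constant coefficients corresponds to such a change of the $w_i$. Hence we may assume that there are formal coordinates $u_1,\dots,u_{r-1},y_1,\dots,y_n$ at $x$ such that $s_i=u_i$ for $i<r$, and
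$$s_r=q(y)+\text{terms of weight at least }3.$$
Here $y_l$ has weight $1$, $u_i$ has weight $2$, and $q$ is as in Lemma \ref{lem:resolve}. The partial derivatives of $q$ generate the ideal $(y)$. Therefore the terms of weight $j\geq3$ which lie in $(y)$ can be removed by adding to the $y_l$ elements of weight $j-1$, and otherwise this affects only terms of weight greater than $j$. In the limit we get $s_r=q(y)+\varphi(u)$. On $P$ the series $\varphi(u)=\varphi(w_1^p,\dots,w_{r-1}^p)$ is a $p$-th power. Setting $w=w_r-\varphi(u)^{1/p}$, we find that the completed local ring of $P$ is
\begin{equation}\label{eq:local}
k[[w_1,\dots,w_{r-1},y,w]]/\big(w^p-q(y)\big).
\end{equation}
In these coordinates $\pi^{-1}(D)_{\mathrm{red}}$ is given by $y=w=0$. In particular, $\pi^{-1}(D\setminus D')_{\mathrm{red}}$ is smooth of dimension $r-1$.

Choose a very ample line bundle $A$ on $Z$ such that $H^e\otimes\rho^*A$ is very ample and $\rho_*(H^e)\otimes A$ is globally generated. The sections
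$$\sum\nolimits_ia_iw_i+g,\qquad\text{where }a_i\in H^0(Z,A)\text{ and }g\in H^0(W,H^e\otimes\rho^*A),$$
embed $P$ into a projective space: the sections $g$ embed $W$, and where some $g$ does not vanish, the functions $a_iw_i/g$ generate $\pi_*\OO_P$ as an $\OO_W$-algebra. Take $r-1$ general such sections
$$h_j=\sum\nolimits_ia_{ji}w_i+g_j,$$
let $X_0\subseteq P$ be their common zero scheme, and let $f_0\colon X_0\to Z$ be the projection. By \eqref{eq:nonfold}, $X_0$ is disjoint from $\pi^{-1}(D')$. By Bertini's theorems it is irreducible of dimension $n$, it is smooth outside $\pi^{-1}(D)$, and it meets $\pi^{-1}(D\setminus D')_{\mathrm{red}}$ transversally in finitely many points. At each of these points we can solve the equations $h_j=0$ for $w_1,\dots,w_{r-1}$ in \eqref{eq:local}, so the completed local ring of $X_0$ is $k[[y,w]]/(w^p-q(y))$.

Thus $X_0$ is normal, and Lemma \ref{lem:resolve} gives a projective resolution $X\to X_0$ which is an isomorphism over the smooth locus. Let $f\colon X\to Z$ be the induced morphism.

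Let $X^\circ\subseteq X_0$ be the complement of $\pi^{-1}(D_{\mathrm{rel}})$ and of the locus where the matrix $a=(a_{ji})$ has rank less than $r-1$. At any point of $P$, the values of the $h_j$ and of $a$ can be prescribed independently, and the matrices of size $(r-1)\times r$ which do not have maximal rank form a set of codimension $2$. Together with \eqref{eq:dimDrel}, this shows that $X^\circ$ is a big open subset of $X_0$. It is smooth, and we also view it as an open subset of $X$.

Set $\sN=\pi^*\sN_W|_{X^\circ}$. As $X^\circ$ avoids $\pi^{-1}(D_{\mathrm{rel}})$, we have
\begin{equation}\label{eq:N}
f^*\Omega^1_Z\subseteq\sN\quad\text{as a subbundle, and}\quad\det\sN=f^*L.
\end{equation}
The image of $\dd h_j$ in the last term of \eqref{eq:OmegaP} is the $j$-th row of $a$, and these rows are linearly independent on $X^\circ$. Hence we obtain an exact sequence of vector bundles
\begin{equation}\label{eq:OmegaX}
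0\to\sN\to\Omega^1_{X^\circ}\to\sQ\to0,\qquad\text{where }\sQ=\pi^*H^{-e}\otimes f^*A^{r-1}.
\end{equation}
In particular, $f^*\Omega^1_Z\to\Omega^1_X$ is injective, so $f$ is surjective and separable.

The map $\det\pi^*\sN_W\to\Omega^{n-1}_{X_0}$ is defined on $X_0\setminus\pi^{-1}(D)$, and it is nonzero by \eqref{eq:OmegaX}. Near a fold, $\sN_W$ is generated by $\dd y_1,\dots,\dd y_n$ with the single relation $\dd q=0$. So near a singular point of $X_0$, a local generator of $f_0^*L$ is sent to a unit multiple of the form $\eta$ from Lemma \ref{lem:resolve}. By that lemma the map extends to $f^*L\to\Omega^{n-1}_X$. This proves (i).

\medskip

\emph{Step 4. The general fibre.} Fix, before making the general choices above, a point $z_0\in Z$, together with trivializations of $A$ and of the $B_j$ and \'etale coordinates $t_1,\dots,t_{r-2}$ near $z_0$. Each point $z$ near $z_0$ then determines a datum
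$$\Big(s_i(z),\ \frac{\partial s_i}{\partial t_l}(z),\ a(z),\ g_j(z)\Big)$$
in the sense of Definition \ref{dfn:datum}. By $(*)$ and the choice of $A$, every datum can occur at $z_0$. By Lemma \ref{lem:good}, the datum is good at $z_0$ for general choices, and hence it is good for all $z$ in a dense open subset of $Z$.

Let $z$ be such a point, and let $V$ and $\sF_0\subseteq\sF$ be as in Definition \ref{dfn:datum} and \eqref{eq:ext}. Then $V\subseteq\rho^{-1}(z)$ and $\sF=\sN_W|_V$. After a linear change which gives $a(z)=(\mathrm{Id}\,|\,0)$, the fibre $Y=f_0^{-1}(z)$ has the equations $w_j=-g_j$ for $j<r$. So $Y$ is the cover $w_r^p=s_r$ of $V$. It is integral, since $\dd s_r|_V\neq0$. It follows that $f_{0*}\OO_{X_0}=f_*\OO_X=\OO_Z$.

Sending a function on $V$ to its $p$-th power and $w_r$ to $s_r$ defines a morphism of $\Fp$-schemes $\iota\colon V\to Y$. It is a homeomorphism, and $\pi\circ\iota=F$. On the open set $\iota^{-1}(X^\circ)$, whose complement in $V$ is finite, we therefore have
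\begin{equation}\label{eq:iota}
\iota^*\sN=F^*\sF,\qquad\iota^*f^*\Omega^1_Z=F^*\sF_0,\qquad\iota^*\sQ=\OO_V(-d).
\end{equation}

\medskip

\emph{Step 5. The proof of} (ii). By Lemma \ref{lem:kempf} applied on $X^\circ$, there are $\ell\geq0$, $c\geq1$, a nonempty finite family of nonzero saturated subsheaves $\sS_i\subseteq F^{\ell*}\Omega^1_{X^\circ}$, and a nonzero section
$$\tau\in H^0\Big(X^\circ,f^*M^c\otimes\bigotimes\nolimits_i\det\sS_i\Big).$$
The $\sS_i$ are subbundles on a big open subset of $X_0$. Let $z\in Z$ be a general point, and keep the notation from Step 4. Then the $\iota^*\sS_i$ are subbundles of $\iota^*F^{\ell*}\Omega^1_{X^\circ}$ on a big open subset of $V$, and $\iota^*\tau\neq0$. Hence
$$\sum\nolimits_i\deg\iota^*\sS_i\geq0.$$
On the other hand, by \eqref{eq:OmegaX} and \eqref{eq:iota}, the bundle $\iota^*F^{\ell*}\Omega^1_{X^\circ}$ is an extension of the negative line bundle $\OO_V(-p^\ell d)$ by $F^{(\ell+1)*}\sF$. By Proposition \ref{pro:subsheaves}, each $\iota^*\sS_i$ has degree at most $0$, and its degree is negative unless it lies in $F^{(\ell+1)*}\sF$. So every $\iota^*\sS_i$ has degree $0$ and lies in $F^{(\ell+1)*}\sF$. By the same proposition, it either has rank $n-1$ or lies in $F^{(\ell+1)*}\sF_0$.

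Since $z$ was general, we conclude that for every $i$ we have
$$\sS_i=F^{\ell*}\sN\qquad\text{or}\qquad\sS_i\subseteq f^*F^{\ell*}\Omega^1_Z.$$
In the first case $\det\sS_i=f^*L^{p^\ell}$ by \eqref{eq:N}. In the second case $\det\sS_i$ embeds into the pullback of $\bigwedge^{\rk\sS_i}F^{\ell*}\Omega^1_Z$, which is the bundle attached to $\Omega^1_Z$ by a polynomial representation of positive degree. Taking the tensor product over all $i$, we see that $\tau$ gives a nonzero section of
$$f^*\big(\Gamma'(\Omega^1_Z)\otimes L^b\otimes M^c\big)$$
on $X^\circ$, where $b\geq0$ and $b+\deg\Gamma'>0$. This section extends to the normal variety $X_0$, and it descends to $Z$ because $f_{0*}\OO_{X_0}=\OO_Z$.
\end{proof}

\section{Irrational nef classes}\label{sec:irrational}

It remains to choose the base. We start from a blowup of the plane at points of a cuspidal cubic. Surfaces of this kind, and the action of the Weyl group on their blowdowns, were studied by Harbourne \cite{Har85}; for us they have the advantage of being available over $\overline{\mathbb F}_p$. Set
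$$\gamma=\frac{3+\sqrt5}{2},\qquad\text{so that }\gamma^2=3\gamma-1.$$

\begin{lem}\label{lem:surface}
There exist a smooth projective rational surface $S$ and classes $\delta_1,\delta_2\in\Pic S$ with $\delta_1^2=\delta_2^2=-2$ and $\delta_1\cdot\delta_2=3$, such that
$$\theta=\delta_1+\gamma\delta_2\in\Pic S\otimes\R$$
is a limit of positive multiples of classes of free rational curves. In particular, $\theta$ is nef.
\end{lem}

\begin{proof}
Let $C$ be the cuspidal rational curve of arithmetic genus $1$. The choice of a smooth point identifies $\Pic C$ with $\Z\oplus k$, and each class of degree $1$ is represented by a unique smooth point. Choose $\tau_0,\dots,\tau_{11}\in k$ linearly independent over $\Fp$. Embed $C$ into $\PP^2$ by the class $(3,\tau_0)$, and let $S$ be the blowup of $\PP^2$ at the points $(1,\tau_i)$ of $C$ for $1\leq i\leq11$. Let $e_0,\dots,e_{11}$ be the standard basis of $\Pic S$. We view $C$ as an anticanonical curve on $S$. By the choice of the $\tau_i$, the kernel of $\Pic S\to\Pic C$ is contained in $p\Pic S$, so it contains no class of square $-2$.

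Call a basis $e'_0,\dots,e'_{11}$ of $\Pic S$ \emph{geometric} if it is the standard basis for some presentation of $S$ as a blowup of $\PP^2$ at $11$ distinct points. In any such presentation the image of $C$ is an irreducible cubic through these points, and no three of them are collinear. Indeed, a line through three of them would contain no fourth one, and its strict transform would be a $(-2)$-curve disjoint from $C$. Consequently, the quadratic transformation centred at any three of the points yields another geometric basis.

Let $G$ be the group generated by the reflections $x\mapsto x+(x\cdot\delta)\delta$ in the classes $\delta=e_0-e_i-e_j-e_l$ with $1\leq i<j<l\leq11$. By the above and by induction, $\sigma e_0,\dots,\sigma e_{11}$ is a geometric basis for each $\sigma\in G$. Hence $\sigma e_0$ is the class of a free rational curve, namely the pullback of a general line.

Now set
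$$\delta_1=e_0-e_1-e_2-e_3,\qquad\delta_2=3e_0-2e_4-e_5-\dots-e_{11}.$$
These classes have the required intersection numbers. The reflections in $e_0-e_4-e_5-e_6$ and then in $e_0-e_4-e_7-e_8$ take $\delta_2$ to $e_0-e_9-e_{10}-e_{11}$. So the reflections $\sigma_1,\sigma_2$ in $\delta_1,\delta_2$ both belong to $G$. Let $\sigma=\sigma_2\sigma_1$ and $\theta'=\delta_1+\gamma^{-1}\delta_2$. A direct computation gives
$$\sigma\theta=\gamma^2\theta,\qquad\sigma\theta'=\gamma^{-2}\theta',\qquad\theta^2=(\theta')^2=0,\qquad\theta\cdot\theta'=5,$$
and $\sigma$ is the identity on the orthogonal complement of $\delta_1$ and $\delta_2$. Therefore
$$\lim_{j\to\infty}\gamma^{-2j}\sigma^je_0=\frac{e_0\cdot\theta'}{5}\,\theta=\frac{1+3\gamma^{-1}}{5}\,\theta,$$
which proves the lemma.
\end{proof}

We use two copies of $S$ in order to impose two opposite inequalities with the same irrational boundary. This imitates the familiar examples of linear matrix inequalities with rational coefficients whose only solution is irrational.

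\begin{pro}\label{pro:base}
Let $Z=S\times S$, with projections $p_1$ and $p_2$. There are classes $L_1,L_2\in\Pic Z$ such that:
\begin{enumerate}
\item[(a)] $L_1+\gamma L_2=p_1^*\theta+(\gamma-1)p_2^*\theta$;
\item[(b)] if $H^0\big(Z,\Gamma(\Omega^1_Z)\otimes L_1^{b_1}\otimes L_2^{b_2}\big)\neq0$ for a polynomial representation $\Gamma$ and integers $b_1,b_2$, then $b_1=b_2=\deg\Gamma=0$.
\end{enumerate}
\end{pro}

\begin{proof}
Set
$$L_1=p_1^*\delta_1-p_2^*(\delta_1+\delta_2),\qquad L_2=p_1^*\delta_2+p_2^*(\delta_1+2\delta_2).$$
Then $b_1L_1+b_2L_2=p_1^*\Delta_1+p_2^*\Delta_2$, where
$$\Delta_1=b_1\delta_1+b_2\delta_2,\qquad\Delta_2=(b_2-b_1)\delta_1+(2b_2-b_1)\delta_2.$$
Taking $(b_1,b_2)=(1,\gamma)$ and using $\gamma(\gamma-1)=2\gamma-1$, we get (a).

We have $(x\delta_1+y\delta_2)\cdot\theta=\sqrt5\,(\gamma x-y)$. Since $\gamma(\gamma-2)=\gamma-1$, this gives
$$\Delta_1\cdot\theta=\sqrt5\,(\gamma b_1-b_2),\qquad\Delta_2\cdot\theta=-\sqrt5\,(\gamma-2)(\gamma b_1-b_2).$$
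Suppose that $b_1$ and $b_2$ are integers which are not both zero. As $\gamma$ is irrational and $\gamma>2$, one of these two numbers is negative. By Lemma \ref{lem:surface} there is a free rational curve $R$ on $S$ such that $b_1L_1+b_2L_2$ has negative degree on $R\times\{\mathrm{pt}\}$ or on $\{\mathrm{pt}\}\times R$. These curves are free on $Z$, so Lemma \ref{lem:free} excludes a nonzero section as in (b). Thus $b_1=b_2=0$. Finally, $Z$ is rational and so carries a very free rational curve, and the same lemma gives $\deg\Gamma=0$.
\end{proof}

We can now prove the main result.

\begin{proof}[Proof of Theorem \ref{main}]
Let $Z$, $L_1$ and $L_2$ be as in Proposition \ref{pro:base}. Theorem \ref{thm:realize} applied to $(Z,L_1)$ gives $f_1\colon X_1\to Z$ with $\dim X_1=6d-2$. Applied to $(X_1,f_1^*L_2)$, it gives $f_2\colon X\to X_1$ with $\dim X=6d^2-2$. Set $f=f_1\circ f_2$.

Suppose that $H^0\big(X,\Gamma(\Omega^1_X)\big)\neq0$ with $\deg\Gamma>0$. By Theorem \ref{thm:realize}(ii) for $f_2$, there are $b\geq0$ and $\Gamma'$ such that $b+\deg\Gamma'>0$ and
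$$H^0\big(X_1,\Gamma'(\Omega^1_{X_1})\otimes f_1^*L_2^b\big)\neq0.$$
If $\deg\Gamma'=0$, then $b>0$ and $H^0(Z,L_2^b)\neq0$. If $\deg\Gamma'>0$, then Theorem \ref{thm:realize}(ii) for $f_1$ gives
$$H^0\big(Z,\Gamma''(\Omega^1_Z)\otimes L_1^{b'}\otimes L_2^{bc}\big)\neq0\qquad\text{with }b'+\deg\Gamma''>0.$$
Both cases contradict Proposition \ref{pro:base}(b). This proves (i).

By Theorem \ref{thm:realize}(i) and since $f_2$ is separable, each of $f^*L_1$ and $f^*L_2$ has a nonzero map to an exterior power of $\Omega^1_X$. Let $g\colon\PP^1\to X$ be a free rational curve. By Lemma \ref{lem:free} we have $\deg g^*f^*L_i\leq0$ for $i=1,2$. Let $R_j\in\Pic S$ be the class of the cycle $(p_j\circ f\circ g)_*[\PP^1]$. It is nef, because the deformations of $g$ sweep out a dense subset of $X$. Proposition \ref{pro:base}(a) yields
$$\theta\cdot R_1+(\gamma-1)\,\theta\cdot R_2\leq0,$$
hence $\theta\cdot R_1=\theta\cdot R_2=0$. By the Hodge index theorem, each $R_j$ is a real multiple of $\theta$. No nonzero multiple of $\theta$ is integral, so $R_1=R_2=0$. This proves (ii). A very free rational curve can be deformed to pass through two general points, so $X$ has no such curve.

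For larger $n$, replace $X$ by $X\times\PP^j$. Property (ii) is clearly preserved. Each $\Gamma(\Omega^1_{X\times\PP^j})$ has a filtration with quotients $\Gamma_1(\Omega^1_X)\boxtimes\Gamma_2(\Omega^1_{\PP^j})$, where $\deg\Gamma_1+\deg\Gamma_2=\deg\Gamma$. So (i) follows from the K\"unneth formula and Lemma \ref{lem:free}.
\end{proof}

We close with the two properties of the examples mentioned in the introduction.

\begin{rem}\label{rem:rcc}
If $Z$ is rationally chain connected in Theorem \ref{thm:realize}, then so is $X$. Indeed, $X_0$ maps by a finite universal homeomorphism onto the subset of $W$ defined by $h_1^p,\dots,h_{r-1}^p$, which are forms of degree $d$ in $rd$ variables. Rational curves in $Z$ lift to this subset by the theorem of Tsen and Lang. Any two points in one of its fibres are joined by a chain of rational curves, by specialization from the smooth Fano complete intersections through these two points \cite[V.2.13]{Kol96}. Finally, the fibres of $X\to X_0$ are rationally chain connected by the proof of Lemma \ref{lem:resolve}. In particular, the varieties constructed for Theorem \ref{main} are rationally chain connected.
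\end{rem}

\begin{rem}\label{rem:twisted}
For integers $b\geq1$, the classes $bL_1+\lfloor\gamma b\rfloor L_2$ stay at a bounded distance from the nef cone of $Z$. By Fujita's vanishing theorem and Castelnuovo--Mumford regularity, they all become effective after adding a fixed ample class. Hence there is an ample line bundle $A$ on the variety $X$ from Theorem \ref{main} such that
$$H^0\big(X,(\Omega^1_X)^{\otimes m}\otimes A\big)\neq0\quad\text{for infinitely many }m.$$
Over the complex numbers, the criterion of \cite{CDP15} produces twisted tensors on every projective manifold which is not rationally connected, and Mumford's conjecture amounts to removing the twist. Theorem \ref{main} shows that in positive characteristic the twist cannot always be removed.
\end{rem}

\end{document}
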